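\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gu}{\mathbf{u}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\mx}{\langle x\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Universality for weighted planar Eulerian orientations]
{Universality and phase transition\\ for weighted planar Eulerian orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of planar Eulerian orientations of size $n$ grows like $\mu^n/(n\log n)^2$, both for general maps and for 4-valent maps. These two estimates come from closed formulas. Is this behaviour universal? We prove that it is, in a family of models with arbitrarily many parameters for which no closed formula is known. Vertices are 4-valent or alternating, alternating vertices have arbitrary weights depending on their degree, and clockwise faces have an arbitrary weight. We show that only two behaviours occur, $\mu^n/(n\log n)^2$ and $\mu^n n^{-5/2}$, and we locate the transition. In particular, we obtain the complete phase diagram of the three-parameter model of Bousquet-M\'elou and Elvey Price. The proof turns the counting problem into a free boundary problem, and the logarithm appears when the boundary forms a corner.
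\end{abstract}

\maketitle

\section{Introduction}

Most natural families of rooted planar maps contain about $\mu^n n^{-5/2}$ objects of size $n$. The growth rate $\mu$ depends on the family, but the exponent does not. Other exponents appear when the maps carry a model of statistical mechanics. They are expected to be universal as well, but they are usually obtained by analysing an exact solution.

This is the situation for \emph{Eulerian orientations}, that is, oriented planar maps in which each vertex has as many incoming as outgoing edges. Their enumeration was proposed by Bonichon, Bousquet-M\'elou, Dorbec and Pennarun~\cite{BBDP}, who bounded their growth rate. Following conjectures of Elvey Price and Guttmann~\cite{EG}, Bousquet-M\'elou and Elvey Price~\cite{BE1} found their generating function, and that of the 4-valent ones. They deduced the estimates
\begin{equation}\label{known}
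2\pi^2\,\frac{(4\pi)^n}{(n\log n)^2}
\qquad\text{and}\qquad
\frac{8\pi^2}{3}\,\frac{(4\sqrt3\,\pi)^n}{(n\log n)^2}.
\end{equation}
The first one is for orientations with $n$ edges, rooted at a corner. The second one is for 4-valent orientations with $n$ vertices, rooted at an edge. Bijective accounts of the generating functions have been given since~\cite{ADS,Budd,Zon}.

Call a vertex \emph{alternating} if incoming and outgoing edges alternate around it. Giving a weight $\omega$ to the alternating vertices of 4-valent orientations yields the six-vertex model, which is solved by theta functions~\cite{ZJ,Kostov,EZ}. In~\cite{BE2}, a weight $v$ per clockwise face is added. The resulting series is characterized there by a non-linear functional equation, which is solved on the three lines $\omega=0$, $\omega=1$ and $v=1$. The general case is unsolved, and we are not aware of any proven asymptotic estimate for $v\neq1$.

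In physics, such models correspond to infinite chains of random matrices. Parisi~\cite{Parisi} and Gross and Klebanov~\cite{GK} predicted that these chains have a \emph{rough} phase, with a logarithmic singularity that does not depend on the potential. They also predicted a Kosterlitz--Thouless transition, beyond which lies a \emph{smooth} phase that behaves like undecorated maps. We prove this picture for Eulerian orientations, without solving the model.

Fix $v>0$ and non-negative weights $w_2,w_3,\ldots$, finitely many of which are non-zero. We consider the planar Eulerian orientations, rooted at an edge, in which each vertex is
\begin{itemize}
\item either non-alternating of degree $4$, with weight $1$,
\item or alternating of degree $2k\ge4$, with weight $w_k$.
\end{itemize}
Each face whose edges are all oriented clockwise has weight $v$. The \emph{size} is the number of edges minus the number of vertices. Let $q_n$ be the total weight in size $n$, and let $Q(t)=\sum_{n\ge1}q_nt^n$. Define $z>0$ and $\gamma$ by
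\[
\sum_k k\,w_kz^{k-1}=1,\qquad \gamma=\sum_k(k-1)\,w_kz^{k-2}.
\]
If all $w_k$ vanish, we set $z=\infty$ and $\gamma=0$.

\begin{theorem}\label{main}
Let $\rho=1/\mu$ be the radius of convergence of $Q$. There is a constant $c>0$ such that, as $n\to\infty$,
\[
q_n\sim
\begin{cases}
c\,\mu^n\,(n\log n)^{-2} &\text{if } (v-1)\rho\le(2-\gamma)z^2\quad\text{(rough phase)},\\[2pt]
c\,\mu^n\,n^{-5/2} &\text{otherwise}\quad\text{(smooth phase)}.
\end{cases}
\]
The model is rough if and only if $v\le v_c$, where $v_c\in(0,\infty]$ depends on the $w_k$ as follows:
\[
\begin{array}{c|c|c|c}
\gamma\le1 & 1<\gamma<2 & \gamma=2 & \gamma>2\\ \hline
v_c=\infty & 1<v_c<\infty & v_c=1 & 0<v_c<1
\end{array}
\]
\end{theorem}

For the model of~\cite{BE2}, where $w_2=\omega$ is the only weight, one has $\gamma=\omega$ and $z=1/(2\omega)$. The theorem thus covers the whole quadrant $\omega\ge0$, $v>0$. It shows that the phase depends on $v$ exactly when $\omega>1$. Here are some other consequences.

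\begin{corollary}\label{cor}
The following numbers are asymptotic to $c\,\mu^n/(n\log n)^2$, for some positive $c$ and $\mu$:
\begin{enumerate}
\item for any $v>0$, the number of all planar Eulerian orientations with $n$ edges, counted with a weight $v$ per vertex;
\item for any $v>0$, the number of 4-valent Eulerian orientations with $n$ vertices, counted with a weight $v$ per clockwise face;
\item for any $d\ge2$, the number of Eulerian orientations of size $n$ whose vertices are 4-valent, or alternating of degree between $6$ and $2d$.
\end{enumerate}
\end{corollary}

We start from the fact that a certain series is an involution. For 4-valent orientations this is a result of~\cite{BE2}. For matrix chains it goes back to Matytsin~\cite{Mat}, and Matytsin and Zaugg~\cite{MZ} used it in a non-rigorous study of the transition. We read this series as the Schwarz function of a plane domain, as is done in Laplacian growth~\cite{MWZ}. Our coordinate on this domain extends Kostov's elliptic parametrization~\cite{Kostov}. The maximum principle and the positivity of the coefficients then leave only two ways for the domain to degenerate. They give the two phases.

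The paper is organized as follows. Section~\ref{sec:dec} establishes the functional equations for small~$t$. Section~\ref{sec:drop} continues their solution up to its first singularity. Sections~\ref{sec:smooth} and~\ref{sec:rough} analyse the two possible singularities. Section~\ref{sec:coef} completes the proofs and checks our constants against~\eqref{known}. Section~\ref{sec:final} lists open questions.

\section{Recursive decompositions of labelled hypermaps}\label{sec:dec}

\subsection{Definitions}
A \emph{hypermap} is here a planar map whose vertices are properly coloured in black and white. White vertices carry integer labels. Each black vertex is of one of two kinds:
\begin{itemize}
\item a \emph{flat} vertex has degree $k\ge2$ and weight $w_k$, and its neighbours all have the same label;
\item a \emph{step} has degree $2$ and weight $1$, and its two neighbours have labels that differ by $1$.
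\end{itemize}
White vertices have weight $t$ and faces have weight $s$.

Let $\gu$ be a word on $\Z$. Consider hypermaps with one additional black vertex of weight $1$, the \emph{root vertex}, whose neighbours read $\gu$ counterclockwise from a marked root edge. Let $\tau(\gu)$ be their generating function. For the empty word, we set $\tau=s$. Then $\tau$ is invariant under cyclic shifts of $\gu$, and under translations and reflections of the labels. We write
\[
W_k=\tau(0^k),\qquad W(x)=\sum_{k\ge0}W_k\,x^{-k-1}.
\]

By duality, an Eulerian orientation is a map whose vertex labels, defined up to translation, change by $\pm1$ along each edge. Clockwise faces become local minima~\cite[Sec.~2.2]{BE2}. Put a black vertex in each face, and join it to the corners that are followed clockwise by a smaller label. Then erase the original edges and the local minima. This is a bijection onto the labelled bicoloured maps in which labels decrease by at most $1$ at each turn around a black vertex. It sends edges to edges, local minima to faces, and the other vertices to white vertices (see~\cite[Sec.~2.2]{BFG}, which extends~\cite{AB}). Alternating vertices of degree $2k$ give flat vertices of degree $k$, and non-alternating 4-valent vertices give steps.

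An orientation of size $n$ has $n+2$ faces, and a root vertex of degree $1$ simply marks a white corner. Hence
\begin{equation}\label{W1Q}
W_1=t^2\big(v+Q(t)\big)\qquad\text{when } s=vt .
\end{equation}

\subsection{Two decompositions}
The first one is a gasket decomposition, in the spirit of~\cite{BBG}. The \emph{positive part} of a hypermap is the subgraph induced by the white vertices with positive labels and by the non-root black vertices adjacent only to them.

A \emph{cap} of degree $k$ is a hypermap with root word $1^k$ that has two properties. First, all neighbours of the root vertex lie in one component $C$ of the positive part. Second, the face of $C$ that contains the root vertex contains nothing else than this vertex and its edges. Let $s^kd_k$ be the generating function of caps of degree $k$, so that $d_k$ ignores the $k$ faces around the root vertex. Set
\[
D(x)=\sum_{k\ge1}d_k\,x^{k-1}.
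\]

\begin{lemma}\label{cap}
If $\gu$ has no positive letter, then $\tau(\gu\,1)=\sum_{k\ge1}d_k\,\tau(\gu\,0^{k-1})$.
\end{lemma}
\begin{proof}
Let $C$ be the component of the positive part that contains the neighbour labelled $1$ of the root vertex. The root vertex lies in a face $F$ of $C$. The edges that leave $C$ into $F$ are one edge to the root vertex and, say, $k-1$ edges to steps whose other neighbour is labelled $0$. Cutting these $k$ edges detaches a cap, made of $C$ and of the contents of its other faces. Contract this cap and the $k-1$ steps into the root vertex. The root word becomes $\gu\,0^{k-1}$. The operation is reversible, and it preserves all faces outside the cap.
\end{proof}

\begin{lemma}\label{root}
For any word $\gu$ on $\{0,1\}$,
\[
\tau(0\gu)=t\,\tau(\gu)+\sum_{\gu=\gu'0\gu''}\tau(0\gu')\,\tau(\gu'')+\tau(0\gu1)+\sum_k(w_k+d_k)\,\tau(0\gu0^{k-1}),
\]
where $w_1=0$.
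\end{lemma}
\begin{proof}
Let $e$ be the root edge. Let $e'$ be the next edge around its white endpoint, on the side of the face that precedes $e$ around the root vertex.

If $e'=e$, we delete this white vertex and obtain the first term. If $e'$ returns to the root vertex, the cycle $ee'$ cuts the hypermap in two. We erase the cycle on the side of the white corner between $e$ and $e'$, and we identify $e$ with $e'$ on the other side. This gives the second term.

Otherwise $e'$ leads to another black vertex. We merge it with the root vertex and identify $e'$ with $e$. Its other neighbours are then appended to the root word. A flat vertex contributes $w_k\tau(0\gu0^{k-1})$, and a step contributes $\tau(0\gu1)$ or $\tau(0\gu(-1))$. We expand the last series with Lemma~\ref{cap}, after reflecting the labels.
\end{proof}

\subsection{An involution}
From now on,
\[
b=s-t,\qquad f(x)=1+\frac bx-\sum_kw_kx^{k-1},\qquad P(x)=\frac{xf(x)}2,\qquad S=W+D.
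\]
Unless stated otherwise, $s=vt$. The polynomial $P$ is concave on $[0,\infty)$, and $P'$ changes sign at $z$. We write $b_+=\max(b,0)$.

Take a hypermap counted by $\tau(\gu)$, with $|\gu|=k$. By Euler's formula, if it has $k+1+n$ white vertices and faces in total, then it has at most $k+2n$ edges. Hence, for $t$ small, $\tau(\gu)\le(Ct)^{k+1}$ and $d_k\le C^kt$ for some constant $C$. Fix a small radius $r_0>0$.

\begin{prop}\label{small}
The following holds for $t$ small enough.
\begin{enumerate}
\item There are real numbers $0\le x_-<x_+=O(t)$, and a function $M$ that is holomorphic for $|x|<r_0$ and positive on $(-r_0,r_0)$, such that
\begin{equation}\label{onecut}
x\big(f(x)-2S(x)\big)=M(x)\sqrt{(x-x_-)(x-x_+)}.
\end{equation}
The square root is cut along $[x_-,x_+]$ and is equivalent to $x$ at infinity. One has $x_-=0$ if and only if $b=0$, and $xS(x)\to b_+$ as $x\to0$.
\item Near the circle $|x|=\sqrt s$, one has $S(S(x))=x$.
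\end{enumerate}
\end{prop}
\begin{proof}
Let $U=D+\sum_kw_kx^{k-1}$. We write $[\,\cdot\,]_{\ge0}$ and $[\,\cdot\,]_{<0}$ for the two parts of a Laurent series.

(1) Apply Lemma~\ref{root} to $\gu=0^j$, and expand $\tau(0^{j+1}1)$ with Lemma~\ref{cap}. With $A=x(f-2D)$, summing over $j$ gives
\[
AW-xW^2=B,\qquad\text{where } B=s-[x(U+D)W]_{\ge0}=s+O(t^2+t|x|).
\]
So $(A-2xW)^2=A^2-4xB$ is holomorphic for $|x|\le r_0$. It is close to $x^2$ on the boundary circle, hence has two zeros in the disc. Setting $x=t\xi$ and dividing by $t^2$, it tends to $(\xi+v-1)^2-4v\xi$. The two zeros are thus real, and equal to $t(1\pm\sqrt v)^2+o(t)$. The value at $0$ is $b^2$, and the remaining claims follow.

(2) The argument is a variant of the master loop equation for matrix chains~\cite{Eynard}. Let
\[
H(x,y)=\sum_{j,k\ge0}\tau(0^j1^k)\,x^{-j-1}y^{-k-1}=\frac{W(y)}x+\frac{H_1(y)}{x^2}+\cdots .
\]
This series is symmetric in $x$ and $y$, and $H_1=[DW]_{<0}$ by Lemma~\ref{cap}. Lemma~\ref{root} gives
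\[
xH-W(y)=tH+(xW(x)-s)H+y\big(xH-W(y)\big)-(xW(x)-s)+[xU(x)H]_{<0},
\]
where the bracket refers to $x$. Equivalently,
\[
x\big(f(x)-S(x)-y\big)(H-1)=(1-y)W(y)+t-x+xy+xU(x)-[xU(x)H]_{\ge0}.
\]
Take $|y|$ of order $\sqrt t$. The right-hand side is holomorphic for $|x|\le r_0$. On the circle $|x|=r_0$, the factor $f-S-y$ is close to $1$ and $H$ is small. So the right-hand side has exactly one zero $Z(y)$ in the disc.

For $|x|$ of order $\sqrt t$, we have $H=\frac s{xy}(1+O(\sqrt t))$. By Rouch\'e's theorem, $H=1$ has a solution close to $s/y$, which must be $Z(y)$. The symmetry of $H$ then gives $Z(Z(y))=y$.

It remains to show that $Z=S$. Integrate $x$ and $x^2$ against the logarithmic derivative of the left-hand side, over $|x|=r_0$. This gives
\[
Z=W+D_1,\qquad Z^2=2H_1+W^2+D_2 .
\]
Here $D_1(y)$ and $D_2(y)$ are the contributions of the factor $f(x)-S(x)-y$, and they are holomorphic for $|y|<r_0$. Hence $[D_1W]_{<0}=H_1=[DW]_{<0}$, so that $(D_1-D)W$ is holomorphic in this disc. Since $W$ has a branch point at $x_+$, this forces $D_1=D$.
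\end{proof}

\section{Analytic continuation via droplets}\label{sec:drop}

\subsection{Definition and first properties}

\begin{definition}\label{defdrop}
A \emph{droplet} with parameters $t,s>0$ consists of three objects. The first is a Jordan domain $\Omega$ of area $\pi s$, symmetric about $\R$, with analytic boundary $\Gamma$. The second is a segment $J=[x_-,x_+]$ in $\Omega\cap[0,\infty)$, with $x_-=0$ if and only if $b=0$. The third is a function $S$, meromorphic near $\overline\Omega\setminus J$ and commuting with complex conjugation. They must satisfy:
\begin{itemize}
\item $S(x)=\bar x$ on $\Gamma$;
\item \eqref{onecut} holds near $J$, with $M$ holomorphic near $J$ and positive on $J$;
\item if $b\le0$, then $S$ has no pole in $\overline\Omega\setminus J$;
\item if $b>0$, then $0\in\Omega$, and the only pole of $S$ is a simple pole at $0$, of residue $b$.
\end{itemize}
\end{definition}

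For $t$ small, $S=W+D$ defines a droplet. Indeed, the antiholomorphic involution $x\mapsto\overline{S(x)}$ is close to the inversion in the circle $|x|=\sqrt s$. It preserves the curve $\Gamma=\{|S(x)|=|x|\}$, on which it is an involution close to the identity. So it is the identity on $\Gamma$. By Stokes' formula, the enclosed area is $\frac1{2i}\oint_\Gamma S\,dx=\pi s$.

For any droplet, we define
\[
\psi(x)=\frac{M(x)\sqrt{(x-x_-)(x_+-x)}}{2\pi x},\qquad
W(x)=\frac{b_+}x+\int_J\frac{\psi(x')\,dx'}{x-x'},\qquad D=S-W.
\]
Then $D$ is holomorphic in $\Omega$, and the area condition gives $\int_J\psi=\min(s,t)$. For $t$ small, these are the functions $W$ and $D$ of Section~\ref{sec:dec}.

The annulus $\Omega\setminus J$ is the conformal image of a cylinder $\{0<\Re\sigma<1/2\}/iT\Z$. We call $T$ the \emph{period}. We normalize the conformal map $x(\sigma)$ so that it sends $i\R$ to $J$, with $x(0)=x_-$ and $x(iT/2)=x_+$. By reflection, $x$ extends to an even meromorphic function near the strip $|\Re\sigma|\le1$, and
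\[
y(\sigma):=S(x(\sigma))=x(1-\sigma).
\]
By~\eqref{onecut}, the two boundary values of $S$ on $J$ add up to $f$. So, near $i\R$,
\begin{equation}\label{diff}
x(\sigma+1)+x(\sigma-1)=f(x(\sigma)).
\end{equation}
If $b\ge0$, let $\sigma_0\in[0,1/2)$ be the zero of $x$. The only poles of $x$ in the strip are then $\pm(1-\sigma_0)$, modulo $iT$. If $b<0$, there is no pole.

The rectangle $\cR=\{0<\Re\sigma<1/2,\ 0<\Im\sigma<T/2\}$ is mapped onto the lower half of $\Omega$. Let $p=x(1/2+iT/2)$ be the right endpoint of $\Omega\cap\R$.

\begin{lemma}\label{signs}
In $\cR$, one has $\Im x<0$, $\Im(x+y)>0$ and $\Im(xy)>0$. The functions $x+y$ and $xy$ increase along the path $0\to\frac12\to\frac12+\frac{iT}2\to\frac{iT}2$, except that $x+y$ has a pole at $\sigma_0$ if $b\ge0$. Moreover,
\begin{equation}\label{bounds}
x_+<p<1,\qquad b<s\le p^2<P(x_+),
\end{equation}
with $P(x_-)\le b$ if $b\ge0$, and $P(x_-)<x_-^2$ if $b<0$.
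\end{lemma}
\begin{proof}
Both $x+y$ and $xy$ are real on the path. On the fourth side of $\cR$, their imaginary parts are $\pi\psi$ and $\pi x\psi$. The product $xy$ is bounded, and $\Im y\ge0$ near the possible pole. The maximum principle gives the signs. The monotonicity then follows from Hopf's lemma and the Cauchy--Riemann equations.

On $\Gamma$ we have $x+y=2\Re x$ and $xy=|x|^2$. So $\Omega$ lies in the disc of radius $p$, and $s\le p^2$. Since $xy=P(x_\pm)$ at the ends of the path, $p^2<P(x_+)\le(b+x_+)/2$. This gives $s+t<x_+$, hence $p^2<x_+<p$ and $p<1$. If $b\ge0$, then $xy=b$ at $\sigma_0$, so $P(x_-)\le b$. If $b<0$, comparing $x+y$ at $0$ and at $1/2$ gives $f(x_-)<2x_-$.
\end{proof}

\subsection{An integral equation}
For $\kappa=2\cos\theta\notin[2,\infty)$, let
\begin{equation}\label{kernel}
K_\kappa(\sigma)=\frac1{2\pi}\int_\R\frac{e^{k\sigma}\,dk}{2\cosh k-\kappa}=\frac{\sin((\pi-\theta)\sigma)}{2\sin\theta\,\sin\pi\sigma}.
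\end{equation}
The integral converges for $|\Re\sigma|<1$. The function $K_\kappa$ decays exponentially as $\Im\sigma\to\pm\infty$, and has residue $-1/(2\pi)$ at $1$. It satisfies $K_\kappa(\sigma+1)+K_\kappa(\sigma-1)=\kappa K_\kappa(\sigma)$. Put
\[
\Pi_\kappa(\sigma)=\sum_{n\in\Z}\big(K_\kappa(\sigma+\sigma_0+inT)+K_\kappa(\sigma-\sigma_0+inT)\big).
\]
Subtract from $x$ the multiple $r\Pi_\kappa$ that removes its poles, and take Fourier transforms in~\eqref{diff}. For any $\kappa$, we obtain
\begin{equation}\label{sys}
x(\sigma)=\int_\R K_\kappa(\sigma-iu)\,\big(f(x(iu))-\kappa\,x(iu)\big)\,du+r\,\Pi_\kappa(\sigma).
\end{equation}
The conditions on the pole of $S$ become:
\begin{equation}\label{side}
\begin{cases}
r=0&\text{if } v<1,\\
\sigma_0=0\ \text{ and }\ x(0)=0&\text{if } v=1,\\
x(\sigma_0)=0\ \text{ and }\ r\,x'(\sigma_0)=2\pi b&\text{if } v>1.
\end{cases}
\end{equation}

We view \eqref{sys}--\eqref{side} as a \emph{system} with parameters $(T,b)$. Its unknowns are the even, continuous, $T$-periodic function $u\mapsto x(iu)$, together with $r$ if $v\ge1$, and $\sigma_0$ if $v>1$. When $v=1$, the parameter $b$ stays equal to $0$ throughout the paper. We allow $T=\infty$, in which case $\Pi_\kappa$ reduces to its term $n=0$.

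By shifting the contour in~\eqref{sys}, any solution extends to a meromorphic solution of~\eqref{diff}. For $T<\infty$ we attach to it the numbers
\[
s=\frac1{2\pi i}\int y\,dx,\qquad W_1=\frac1{2\pi i}\int xy\,dx,\qquad \mx=\frac1{iT}\int x\,d\sigma,
\]
where the integrals run from $1/2$ to $1/2+iT$. For a droplet, $s$ and $W_1$ have their earlier meaning, and $\mx$ is also the mean of $x$ over $[0,iT]$.

\begin{lemma}\label{var}
Consider a solution of the linearized system with $\delta b=0$. Let $\delta T$ be the variation of $T$, and let $\delta x$, $\delta y$ be the variations of $x$, $y$ at fixed $\sigma$. Then $\varphi=x'\delta y-y'\delta x$ is constant, and
\begin{equation}\label{vars}
\delta s=\frac{T\varphi}{2\pi},\qquad \delta W_1=\mx\,\delta s .
\end{equation}
Assume that $\varphi=0$. Then $\eta=\delta x/x'$ extends to an odd, $1$-periodic meromorphic function, with $\eta(\sigma+iT)=\eta(\sigma)-i\,\delta T$. In the strip $0\le\Re\sigma\le1/2$, it can only have poles where $x'=y'=0$.
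\end{lemma}
\begin{proof}
We have $\delta x(\sigma+iT)=\delta x(\sigma)-i\,\delta T\,x'(\sigma)$, and likewise for $y$. So $\varphi$ is $iT$-periodic. The relation $y(\sigma)=x(1-\sigma)$ gives $\varphi(1-\sigma)=\varphi(\sigma)$. The relation $y(\sigma)+y(-\sigma)=f(x(\sigma))$ gives $\varphi(-\sigma)=\varphi(\sigma)$.

Next, $\varphi$ is regular at $\sigma_0$. If $v>1$, write $x\varphi=x'\delta(xy)-(xy)'\delta x$. At $\sigma_0$, this equals $x'\delta b=0$ by the linearization of~\eqref{side}. If $v=1$, then $x'=O(\sigma)$ and $\delta x=O(\sigma^2)$, while $y$ and $\delta y$ have at most simple poles at $0$.

So $\varphi$ extends to an elliptic function without poles, which is constant. Formulas~\eqref{vars} follow by integrating by parts.

If $\varphi=0$, then $\eta=\delta x/x'=\delta y/y'$. Hence $\eta(-\sigma)=\eta(1-\sigma)=-\eta(\sigma)$, and the remaining claims follow. For $v=1$, regularity at $0$ comes from $\delta x=O(\sigma^2)$ and $x''(0)\ne0$.
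\end{proof}

\begin{prop}\label{open}
Every droplet belongs to an analytic family of droplets parametrized by $(s,b)$. Locally, these are the only solutions of the system with the given values of $s$ and $b$.
\end{prop}
\begin{proof}
Rescale $u$ by $T$. Take $T$ as one more unknown, and the value of $s$ as one more equation. Convolution with $K_\kappa$ is compact, so the linearized system is Fredholm of index $0$.

An element of its kernel has $\delta s=0$, hence $\varphi=0$. For a droplet, $x'$ vanishes in the strip $0\le \Re\sigma\le1/2$ only at the preimages of $x_\pm$. At these points $y'\ne0$, because $M>0$. So $\eta$ is entire and $\eta'$ is constant. Being $1$-periodic and odd, $\eta$ vanishes. Hence $\delta x=0$ and $\delta T=0$, and the variations of $r$ and $\sigma_0$ vanish too.

The implicit function theorem now applies. By uniqueness, the solutions commute with conjugation when $s$ and $b$ are real. The conditions of Definition~\ref{defdrop} are open among such solutions.
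\end{proof}

\subsection{Positivity}
Let $(0,t_1)$ be the largest interval on which the droplets of Proposition~\ref{small} continue analytically along the ray $s=vt$. By~\eqref{bounds}, $t_1<\infty$. We write $\partial=\partial_t+\partial_s$ for the derivative with respect to $s$ at fixed $b$.

\begin{lemma}\label{pos}
For $t<t_1$, the series $W_k$ and $d_k$ converge, and they give the functions $W$ and $D$ of the droplet. Identity~\eqref{onecut} extends to the disc $|x|<p$. There $M(0)\le1$, and all other Taylor coefficients of $M$ are non-positive. Moreover,
\begin{equation}\label{M0}
M(0)\sqrt{x_-x_+}=|b|,\qquad\text{hence}\qquad x_-\ge b^2 .
\end{equation}
Finally,
\begin{equation}\label{convex}
\partial\mx=o\big(1/(t_1-t)\big)\qquad\text{as } t\to t_1 .
\end{equation}
\end{lemma}
\begin{proof}
By Pringsheim's theorem, a power series with non-negative coefficients is singular at each boundary point of its domain of convergence that has positive coordinates. The moments of $W$ are analytic along the ray. The function $D$ is analytic in $(x,t)$ along the path $(x_+(t),t)$, and from there up to $x=p$. This proves the convergence statements.

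With $A=x(f-2D)$ as before, \eqref{onecut} gives
\[
M=\left[\frac{A(x)}{\sqrt{(x-x_-)(x-x_+)}}\right]_{\ge0},\qquad A(x)=b+x-\sum_k(w_k+2d_k)x^k .
\]
The inverse square root equals $x^{-1}$ plus a series in $x^{-2},x^{-3},\ldots$ with non-negative coefficients. This gives the signs. Letting $x\to0$ in~\eqref{onecut} gives~\eqref{M0}.

By~\eqref{vars}, $\mx=\partial W_1$ is a series in $t$ and $s$ with non-negative coefficients. On the ray it is increasing, convex and less than $1$. So its derivative along the ray is $o(1/(t_1-t))$. By positivity, $\partial\mx$ is at most $\max(1,1/v)$ times this derivative.
\end{proof}

In particular, $M$ is concave and non-increasing on $[0,x_+]$.

\subsection{The last droplet}
Let $b_c=(v-1)t_1$.

\begin{prop}\label{limit}
Along some sequence $t_n\uparrow t_1$, the period tends to a limit $T_c\in(0,\infty]$, and the droplets converge to a solution of the system with parameters $(T_c,b_c)$. This solution has $x_-<x_+$, $\sigma_0<1/2$, and $M>0$ on $[0,x_+)$. It satisfies the three sign conditions of Lemma~\ref{signs}. One of the following holds.
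\begin{itemize}
\item[(S)] $T_c<\infty$. The limit satisfies Definition~\ref{defdrop}, except that $M$ has a simple zero at $x_+$. Moreover $P'(x_+)<0$.
\item[(R)] $T_c=\infty$. In the strip $0\le\Re\sigma\le1/2$, the derivatives $x'$ and $y'$ have no common zero, and $x(\sigma)\to x_+$ as $\Im\sigma\to\infty$. On the imaginary axis, the convergence is uniform on the whole period $|\Im\sigma|\le T/2$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Compactness.} By Lemma~\ref{pos}, $|M|\le2$ for $|x|\le x_+$. So we may assume that $x_\pm$, $T$ and $\sigma_0$ converge, and that $M$ converges in the open disc of radius $x_+$. The mass $\int\psi=\min(s,t)$ does not tend to $0$. Hence $x_-<x_+$ and $M\not\equiv0$ in the limit. By concavity, $M>0$ on $[0,x_+)$. Since $J$ does not shrink and $\Omega$ lies in the unit disc, $T_c>0$.

Assume that $v>1$ and $\sigma_0\to1/2$. By Lemma~\ref{signs}, $|x|^2>b$ on $\Gamma$. With~\eqref{M0}, this shows that $\Omega\setminus J$ contains a fixed disc around $0$. By Harnack's inequality, the positive harmonic function $1-2\Re\sigma(x)$ tends to $0$ on this disc. The maximum principle gives $|\Im(xS)|\le C(1-2\Re\sigma)$, because $x\psi$ is bounded. So the limit of $xS$ is constant near $0$. This is impossible, since by~\eqref{onecut} this limit has a branch point at $x_-$. Thus $\sigma_0<1/2$ in the limit.

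Now use~\eqref{sys} with $\kappa=0$, where $K_0(\sigma)=1/(4\cos(\pi\sigma/2))$. By~\eqref{M0}, $f$ is bounded on $J$. Since $\Pi_0(0)\ge1/2$, the number $r$ is bounded too. By Montel's theorem, a subsequence converges to a solution of the system.

\emph{Non-degeneracy.} The limit is not constant, so it is injective in the open half-cylinder. The three imaginary parts of Lemma~\ref{signs} do not vanish identically, so their signs remain strict.

Hopf's lemma applied to $\Im x$ shows that $x'\ne0$ on the open left, top and bottom sides of $\cR$. At the left corners, the sign of $\Im x$ forces $x''\ne0$.

Hopf's lemma applied to $\Im(x+y)$ shows that $\partial_u\Re x(1/2+iu)>0$ on the open right side. If $\Im x$ vanished at a point of this side, Hopf's lemma applied to $\Im x$ would give the opposite inequality there. So the image of this side is a graph that lies strictly below $\R$.

Finally, suppose that $x'=0$ at a right corner. The sign of $\Im x$ forces $x''\ne0$. Then $x+y$ and $2x$ agree to second order at this corner, although their imaginary parts have opposite signs in $\cR$. So $x'\ne0$ at the right corners.

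\emph{The case $T_c<\infty$.} We have shown that $\Gamma$ is an analytic Jordan curve disjoint from $J$. If $M(x_+)$ were positive, Proposition~\ref{open} would continue the family beyond $t_1$. So $M(x_+)=0$, and this zero is simple by concavity. With $\sigma'=\sigma-iT/2$, we then have
\[
xy=P(x_+)+\tfrac12P'(x_+)\,x''(iT/2)\,\sigma'^2+O(\sigma'^3).
\]
Since $\Im(xy)>0$ and $\Im x<0$ in $\cR$, this forces $P'(x_+)<0$.

\emph{The case $T_c=\infty$.} The function $x'$ vanishes only at $\sigma=0$, where $y'\ne0$ because $M(x_-)>0$. As $u\to\infty$, $x(iu)$ increases to a limit $\ell\le x_+$. By~\eqref{sys}, $f(\ell)=2\ell$, and $x(\sigma)\to\ell$ in the whole strip. So, for $n$ large, the curve $\Gamma$ passes arbitrarily close to $\ell$.

On $\Gamma$ we have $S(x)=\bar x$ and $|S'(x)|=1$. By~\eqref{onecut}, $|\Im S|$ is bounded below near each interior point of $J$, and $|S'|$ is large near $x_-$. Hence $\ell=x_+$. Uniform convergence follows, because $x(iu)$ is monotone on $[0,T/2]$ and bounded by $x_+$.
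\end{proof}

\section{Singular analysis when the period stays finite}\label{sec:smooth}

\begin{prop}\label{propS}
In case \textup{(S)}, one has $W_1=A(t)+B(t)(t_1-t)^{3/2}$ near $t_1$, where $A$ and $B$ are analytic and $B(t_1)\ne0$.
\end{prop}
\begin{proof}
At the limit solution, $x'$ and $y'$ have a single common zero, namely $iT/2$, and it is a simple zero of $x'$. So $\varphi=0$ for every variation with $\delta b=0$. If also $\delta T=0$, then $\eta$ is elliptic, with at most one simple pole per cell. It is therefore constant, and thus zero. Hence the solutions form an analytic family parametrized by $(T,b)$ near $(T_c,b_c)$. This family contains the droplets at $t_n$ for $n$ large.

Take the variation $\delta=\partial_T$ at $(T_c,b_c)$. Now $\eta(\sigma+iT)=\eta(\sigma)-i$, so $\eta$ does have a pole at $iT/2$, with some residue $\beta\ne0$. Thus
\[
\eta'(\sigma)=-\beta\,\wp(\sigma-iT/2)+\text{const},
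\]
where $\wp$ is the Weierstrass function of periods $1$ and $iT$.

Evaluating $\varphi$ at $iT/2$ gives, throughout the family,
\[
\partial_Ts=-\frac T{2\pi}\,\partial_Tx_+\cdot y'(iT/2).
\]
At $(T_c,b_c)$, we have $\partial_Tx_+=\beta x''(iT/2)\ne0$. Since the zero of $M$ is simple, $y-f(x)/2\sim c_3(\sigma-iT/2)^3$ with $c_3\ne0$. The variation of this function is $\eta$ times its derivative. So $y'(iT/2)$ vanishes, and its derivative in $T$ is $3\beta c_3$. Therefore
\[
\partial_Ts=0,\qquad \partial_T^2s\ne0 .
\]

Next, an integration by parts gives
\[
T\,\partial_T\mx=\beta\int_0^T\wp\big(\tfrac12+iu-\tfrac{iT}2\big)\Big(\Re x\big(\tfrac12+iu\big)-\mx\Big)\,du .
\]
Both factors are real, symmetric about $T/2$, and strictly monotone on $[0,T/2]$. The second one has mean zero. Hence $\partial_T\mx\ne0$.

Let $T_c(b)$ be the nearby zero of $\partial_Ts$. Let $s_c(b)=s(T_c(b),b)$ and $\eps=s_c(b)-s$. Then $T$ is an analytic function of $\sqrt\eps$ and $b$, and the coefficient of $\sqrt\eps$ in $\mx$ is non-zero. By~\eqref{vars}, $W_1$ is analytic in $(\eps,b)$ up to a term $\eps^{3/2}B_1(\eps,b)$, with $B_1$ analytic and $B_1(0,b_c)\ne0$.

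On the ray, $\eps=h(t):=s_c((v-1)t)-vt$. It remains to check that $h'(t_1)\ne0$. Otherwise $T-T_c(b)=O(t_1-t)$ along the sequence $t_n$. Then $|\partial\mx|=|\partial_T\mx/\partial_Ts|\ge c/(t_1-t)$, which contradicts~\eqref{convex}.

The expansion thus holds near $t_n$ for some large $n$, with one choice of the square root. It extends up to $t_1$ by analytic continuation.
\end{proof}

\section{Singular analysis when the period diverges}\label{sec:rough}

In this section we assume~(R). We write $\ell=x_+$ for the limit solution, and we recall that $f(\ell)=2\ell$. Let
\[
\kappa=f'(\ell),\qquad a(\sigma)=\ell-x(\sigma),\qquad \cN(a)=f(\ell)-f(\ell-a)-\kappa a=O(a^2).
\]
The function $a(iu)$ is positive, and decreases to $0$ as $|u|$ grows. We write $*$ for convolution along the imaginary axis.

\subsection{The corner}
The next lemma says that the limit domain has a corner of angle $\theta$ at $\ell$.

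\begin{lemma}\label{corner}
One has $\kappa=2\cos\theta$ with $0<\theta\le\pi$. In particular $P'(\ell)=\ell(2+\kappa)/2\ge0$. For some $\nu>0$,
\begin{equation}\label{tail}
a(\sigma)=(c_0-ic_1\sigma)\,e^{i\theta\sigma}+O\big(e^{-(\theta+\nu)\Im\sigma}\big)
\end{equation}
as $\Im\sigma\to+\infty$ with $|\Re\sigma|\le3/4$. If $\theta<\pi$, then $c_1=0$ and $c_0>0$. If $\theta=\pi$, then $c_1>0$.
\end{lemma}
\begin{proof}
We first show that $\kappa<2$. The function $g(x)=P(x)-x^2$ is strictly concave, with $g(0)=b/2$, $g(\ell)=0$ and $g'(\ell)=\ell(\kappa-2)/2$. This settles the case $b\ge0$.

If $b<0$, then $f$ is strictly concave and $r=0$. If we had $\kappa\ge2$, then~\eqref{sys} would give $a>2K_0*a$ on the axis. But $2K_0(iu)$ is a probability density with exponential tails, and $a\to0$. So the integral of $a-2K_0*a$ over $|u|\le U$ tends to $0$ as $U\to\infty$, which is a contradiction.

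We may thus write~\eqref{sys} as
\begin{equation}\label{eqa}
a=K_\kappa*\cN(a)-r\,\Pi_\kappa .
\end{equation}
Since $\cN(a)=o(a)$ at infinity, this gives on the axis
\begin{equation}\label{boot}
|a|\le C_\epsilon\,e^{-\alpha|u|}+\epsilon\,\big(e^{-\alpha|\cdot|}*|a|\big).
\end{equation}
Here $\alpha>0$ is any exponent smaller than the decay rate of $K_\kappa$, and $\epsilon$ is arbitrarily small. Iterating this inequality shows that $a$ decays exponentially.

Next, $\Re a$ is harmonic and bounded for $|\Re\sigma|\le1/2$. It is positive on the boundary, because $\Re x$ increases to $\ell$ there. Poisson's formula gives
\[
a(iu)=\int_\R\frac{\Re a(1/2+iu')}{\cosh\pi(u-u')}\,du'\ \ge\ c\,e^{-\pi|u|}.
\]
So the Laplace transform $\hat a(\zeta)=\int a(iu)e^{\zeta u}du$ has an abscissa of convergence $\theta\in(0,\pi]$. By~\eqref{eqa},
\[
(2\cos\zeta-\kappa)\,\hat a(\zeta)=\widehat{\cN(a)}(\zeta)-2r\cos(\zeta\sigma_0).
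\]
The right-hand side is holomorphic for $|\Re\zeta|<2\theta$. The Laplace transform of a positive function is singular at its abscissa of convergence~\cite[Ch.~II, Thm.~5b]{Widder}. Hence $\kappa=2\cos\theta$.

Inserting the expansion of~\eqref{kernel} into~\eqref{eqa} now gives~\eqref{tail}, with real constants, and with $c_1=0$ if $\theta<\pi$. In that case $c_0\ne0$ by the definition of the abscissa, and $c_0>0$ because $a>0$.

Assume finally that $\theta=\pi$. The function $xy$ is symmetric about $\sigma=1/2$, and its real part on $i\R$ is $P(x)$. Since $P(\ell)=\ell^2$, Poisson's formula in the strip $0\le\Re\sigma\le1$ gives
\[
2\ell\,\Re a(1/2+iu)\ \ge\ \ell^2-|x(1/2+iu)|^2=\int_\R\frac{P(\ell)-P(x(iu'))}{\cosh\pi(u-u')}\,du'\ \ge\ c\,e^{-\pi|u|}.
\]
The last inequality holds because $P$ increases on $[0,\ell]$. By~\eqref{tail}, $\Re a(1/2+iu)$ equals $\frac{c_1}2e^{-\pi u}+o(e^{-\pi u})$. So $c_1>0$.
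\end{proof}

\subsection{Solutions with a large period}
Since $\kappa\ne2$, the equation $f(x)=2x$ has a simple root $\ell(b)$ near $\ell$ for complex $b$ near $b_c$. We define $\kappa$, $a$ and $\cN$ for such $b$ using $\ell(b)$. We keep the notation $\theta$ for the angle at $b_c$, and we set
\[
I=\int_\R a(iu)\,du>0
\]
for the limit solution.

\begin{lemma}\label{glue}
Let $\theta/2<\alpha<\theta$. There exist $\nu,T_0>0$ and a holomorphic family of solutions of the system, defined for
\[
\Re T>T_0,\qquad|\Im T|<2\pi/\theta,\qquad|b-b_c|<\nu .
\]
It contains the droplets at $t_n$ for $n$ large, and satisfies uniformly
\begin{equation}\label{crude}
\partial_Ts=O(e^{-\alpha\Re T}),\qquad T\big(\ell(b)-\mx\big)=I(b)+O(e^{-\nu\Re T}),
\end{equation}
with $I(b)$ holomorphic and $I(b_c)=I$. At $b=b_c$, there is $C>0$ such that
\begin{equation}\label{sharp}
\partial_Ts=C\,T^j\,e^{-\theta T}\big(1+O(1/T)\big),
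\end{equation}
where $j=1$ if $\theta<\pi$, and $j=2$ if $\theta=\pi$.
\end{lemma}
\begin{proof}
\emph{Construction.} Write $T=\lambda L$, with $L$ real and $\lambda$ complex and close to $1$. We look for an even, continuous, $L$-periodic function $A(u)=a(i\lambda u)$ such that
\begin{equation}\label{tilt}
A(u)=\lambda\int_\R K_\kappa\big(i\lambda(u-u')\big)\,\cN(A(u'))\,du'-r\,\Pi_\kappa(i\lambda u),
\end{equation}
together with~\eqref{side}. We use the supremum norm. We allow $L=\infty$, with functions that vanish at infinity. The equations are holomorphic in the unknowns and in $(\lambda,b)$, with bounds that are uniform in $L$.

Let $A_L$ be the limit solution, restricted to $|u|\le L/2$ and extended periodically. At $(\lambda,b)=(1,b_c)$, it solves the equations up to an error that tends to $0$ with $1/L$. We claim that the linearization at $A_L$ has a uniformly bounded inverse for $L$ large, including $L=\infty$.

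This operator is Fredholm of index $0$. So if the claim fails, there are unit vectors whose images tend to $0$, along a sequence $L\to\infty$. Up to $o(1)$, such a vector $\delta A$ equals $K_\kappa*(\cN'(A_L)\,\delta A)$ plus the variation of $-r\Pi_\kappa$. These terms are equicontinuous, and uniformly small when $|u|\le L/2$ is large. A subsequence therefore converges to a non-zero solution $\delta x$ of the linearized system at $T=\infty$. By the same formula, $\delta x=O(e^{-\alpha|\Im\sigma|})$.

The proof of Lemma~\ref{var} shows that $\varphi$ is entire and $1$-periodic. It tends to $0$ at $\pm i\infty$, so it vanishes. By~(R), $\eta$ is then entire, odd and $1$-periodic. By~\eqref{tail}, it is $O(e^{(\theta-\alpha)|\Im\sigma|})$, with $\theta-\alpha<2\pi$. So $\eta$ is constant, hence zero. This contradiction proves the claim.

The implicit function theorem now gives a unique solution in a ball of fixed radius around $A_L$. This holds for $L$ large and $(\lambda,b)$ in a fixed neighbourhood of $(1,b_c)$, and the solution is holomorphic in $(\lambda,b)$. By uniqueness for real $\lambda$, and then by analytic continuation, the function $a(\sigma)$ depends only on $T=\lambda L$ and $b$. By the uniform convergence in~(R), the family contains the droplets at $t_n$.

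\emph{Estimates.} Fix $\alpha<\alpha'<\theta$, and shrink the neighbourhood. The argument of~\eqref{boot} gives
\[
|A(u)|\le Ce^{-\alpha'|u|}\qquad\text{for }|u|\le L/2 .
\]
So the solution with $L=\infty$ solves~\eqref{tilt} up to $O(e^{-\alpha'L/2})$. Hence it differs from $A$ by $O(e^{-\alpha'L/2})$ on $|u|\le L/2$, and the same bound holds for $r$ and $\sigma_0$. Integrating $A$ over a period gives the second estimate in~\eqref{crude}.

Evaluate $\varphi$ at $\sigma=1/2+iT/2$, where $x=y=p$ and $y'=-x'$. By~\eqref{vars},
\begin{equation}\label{tip}
\partial_Ts=\frac T\pi\,\partial_Tp\cdot x'\big(\tfrac12+\tfrac{iT}2\big).
\end{equation}
Near this point, $a=O(e^{-\alpha'L/2})$. Cauchy's inequalities, applied in a slightly larger domain, then give the first estimate in~\eqref{crude}.

Now let $b=b_c$ and $\sigma=iT/2+\sigma'$, with $\sigma'$ near $1/2$. In the integral formula for $a(\sigma)$, split the contour into periods centred at the points $inT$. The periods $n\notin\{0,1\}$ contribute $O(e^{-\alpha'L})$.

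In the periods $n=0$ and $n=1$, replace $K_\kappa$ by its leading term, and $A$, $r$, $\sigma_0$ by their values for $L=\infty$. Then extend each integral to the whole line. The next term of $K_\kappa$ decays at a rate larger than $\theta$, the function $\cN$ is quadratic, and $2\alpha'>\theta$. So the total error is $O(e^{-(\theta+\nu)L/2})$ for some $\nu>0$.

What remains is the main term of~\eqref{tail} at $\sigma$, plus the same term at $iT-\sigma$. Up to this error,
\[
a(\sigma)=e^{-\theta T/2}\big((2c_0+c_1T)\cos\theta\sigma'+2c_1\sigma'\sin\theta\sigma'\big).
\]
Substituting in~\eqref{tip} gives~\eqref{sharp}, with $C=c_0^2\theta^2\sin\theta/\pi$ if $\theta<\pi$, and $C=\pi c_1^2$ if $\theta=\pi$.
\end{proof}

\subsection{The singular expansion}
By~\eqref{crude} and~\eqref{vars}, $s$ and $W_1$ have limits $s_c(b)$ and $W_c(b)$ as $T\to\infty$. These limits are holomorphic in $b$. As in Section~\ref{sec:smooth}, put $h(t)=s_c((v-1)t)-vt$, so that $h(t_1)=0$.

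\begin{prop}\label{propR}
In case \textup{(R)}, one has $h'(t_1)<0$. The series $W_1$ continues analytically to the points near $t_1$ with $|\arg(t_1-t)|<2\pi/3$. As $t\to t_1$ in this sector,
\[
\frac{d^2W_1}{dt^2}\sim\frac{I\,\theta\,|h'(t_1)|}{(t_1-t)\log^2(t_1-t)} .
\]
\end{prop}
\begin{proof}
Take $\alpha=9\theta/10$, and let
\[
\eps(T,b)=s_c(b)-s(T,b),\qquad\Lambda(T,b)=W_1(T,b)-W_c(b)+\ell(b)\,\eps(T,b).
\]
Both functions are $O(e^{-\alpha\Re T})$. By Cauchy's inequality in $b$,
\begin{equation}\label{freeze}
\eps(T,b)-\eps(T,b_c)\quad\text{and}\quad\Lambda(T,b)-\Lambda(T,b_c)\quad\text{are}\quad O\big(|b-b_c|\,e^{-\alpha\Re T}\big).
\end{equation}

At $b=b_c$, integrating~\eqref{sharp} gives $\eps=(C/\theta)\,T^je^{-\theta T}(1+O(1/T))$. So $\log(1/\eps)$ has derivative $\theta+O(1/T)$ in $T$. We can thus invert this relation for small $\eps$ with $|\arg\eps|<\pi$, and the inverse satisfies $T(\eps)\sim\theta^{-1}\log(1/\eps)$. Let $\Lambda_c(\eps)=\Lambda(T(\eps),b_c)$. By~\eqref{vars} and~\eqref{crude},
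\begin{equation}\label{Lc}
\Lambda_c'(\eps)=\ell-\mx=\frac{I+O(e^{-\nu\Re T})}T,\qquad\text{hence}\qquad\Lambda_c''(\eps)\sim\frac{I\,\theta}{\eps\log^2\eps}.
\end{equation}

On the ray, $T$ is determined by the equation
\begin{equation}\label{ray}
\eps\big(T,(v-1)t\big)=h(t).
\end{equation}
Suppose that $h'(t_1)=0$. Along the sequence $t_n$, \eqref{freeze} gives
\[
e^{-\theta T}=O\big((t_1-t)^2+(t_1-t)e^{-\alpha T}\big),\qquad\text{hence}\qquad e^{-\theta T/2}=O(t_1-t).
\]
By~\eqref{crude}, $\partial_T\mx\sim I/T^2$. Therefore
\[
|\partial\mx|=\left|\frac{\partial_T\mx}{\partial_Ts}\right|\ge\frac{c\,e^{\alpha T}}{T^2}\ge c'(t_1-t)^{-3/2},
\]
which contradicts~\eqref{convex}. So $h'(t_1)\ne0$. Then \eqref{freeze} and~\eqref{ray} give $h(t_n)\sim\eps(T,b_c)>0$, so that $h'(t_1)<0$.

Now let $t$ be near $t_1$, with $|\arg(t_1-t)|<3\pi/4$. By~\eqref{freeze} and Rouch\'e's theorem, \eqref{ray} has a unique solution close to $T(h(t))$. It is holomorphic in $t$, and it is the period of the droplet when $t$ is near $t_n$. This provides the analytic continuation of $W_1$.

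For this solution, $e^{-\alpha\Re T}=O(|t_1-t|^{1/2})$. Using~\eqref{freeze} again, and the fact that $\Lambda_c'$ is bounded, we obtain
\[
W_1=W_c(b)-\ell(b)\,h(t)+\Lambda_c(h(t))+O\big(|t_1-t|^{3/2}\big),\qquad b=(v-1)t .
\]
The first two terms are analytic at $t_1$. We differentiate twice in a smaller sector and apply~\eqref{Lc}.
\end{proof}

\section{Asymptotic analysis}\label{sec:coef}

\subsection{The coefficients}
The series $W_1$ is analytic on $[0,t_1)$. By Propositions~\ref{propS} and~\ref{propR}, it is finite and singular at $t_1$. Hence $\rho=t_1$.

\begin{lemma}\label{aper}
The point $\rho$ is the only singularity of $Q$ on the circle $|t|=\rho$.
\end{lemma}
\begin{proof}
We use Tutte's decomposition into blocks~\cite{Tutte}. Call a hypermap a \emph{block} if it has a black vertex and no white cut vertex. Every hypermap that is rooted at a white corner and has an edge is obtained, in a unique way, from a rooted block by inserting a rooted hypermap in each white corner.

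So $N=W_1/(st)=1+Q/v$ satisfies $N=\Psi(t,N)$, where $\Psi$ has non-negative coefficients. A block of size $n$ with $e$ edges contributes a multiple of $t^nN^e$, and $e\ge n$. Differentiating the equation for $t<\rho$ shows that $\partial_N\Psi(\rho,N(\rho))\le1$.

Let $|t|=\rho$ with $t\ne\rho$. Since $q_1>0$, we have $|N(t)|<N(\rho)$. Because $e\ge n$, the series $\Psi$ converges in a neighbourhood of $(t,N(t))$. Moreover $|\partial_N\Psi|<1$ at this point. By the implicit function theorem, $N$ is analytic at $t$.
\end{proof}

We can now apply the transfer theorems of singularity analysis~\cite[Ch.~VI]{FS} to~\eqref{W1Q}. In case~(S) they give $q_n\sim c\,\mu^nn^{-5/2}$ with $c>0$. In case~(R) they give
\begin{equation}\label{ampl}
q_n\sim I\,\theta\,|h'(\rho)|\,\frac{\mu^{n+1}}{(n\log n)^2}.
\end{equation}

\subsection{Location of the transition}
All quantities now refer to the limit solution, so that $b=(v-1)\rho$. If all $w_k$ vanish, then $P'>0$ and case~(S) cannot occur. Otherwise, consider again the concave function $g(x)=P(x)-x^2$. It satisfies
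\[
g'(z)=-2z<0,\qquad 2g(z)=b-(2-\gamma)z^2 .
\]
In case~(R), Lemma~\ref{corner} gives $x_+\le z$, $g(x_+)=0$ and $g'(x_+)<0$. Hence $g(z)\le0$. In case~(S), we have $x_+>z$, and $g(x_+)>0$ by~\eqref{bounds}. Hence $g(z)>0$. This proves the first part of Theorem~\ref{main}.

Since $W_1$ has non-negative coefficients in $t$ and $s$, the radius $\rho$ is a non-increasing function of $v$, while $v\rho$ is non-decreasing. So $b=(v-1)\rho$ is continuous and strictly increasing in $v$, and it vanishes at $v=1$. This gives a threshold $v_c\in[0,\infty]$, which equals $1$ when $\gamma=2$, exceeds $1$ when $\gamma<2$, and is less than $1$ when $\gamma>2$. Three points remain.

\smallskip
\emph{If $\gamma\le1$, then $v_c=\infty$.} In case~(S), \eqref{bounds} gives $b<P(z)=(b+\gamma z^2)/2$. So $(2-\gamma)z^2<b<\gamma z^2$, which forces $\gamma>1$.

\smallskip
For the other two points, note that concavity and~\eqref{M0} give $M(x)\ge|b|(1-x/x_+)$ on $J$. So, if $|b|$ stays bounded below, the length of $J$ tends to $0$ when $\int\psi=\min(s,t)$ does.

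\smallskip
\emph{If $\gamma>1$, then $v_c<\infty$.} Otherwise~(R) holds for all $v$. As $v\to\infty$, the parameter $b$ increases to a finite positive limit. So $t\to0$ and $x_+-x_-\to0$. Lemma~\ref{signs} gives $P(x_-)\le b\le P(x_+)=x_+^2$. In the limit, $b=P(x_+)=x_+^2$, that is,
\[
\frac1{x_+}-\sum_kw_kx_+^{k-2}=1 .
\]
The left-hand side is decreasing in $x_+$, and equals $\gamma>1$ at $z$. This contradicts $x_+\le z$.

\smallskip
\emph{The threshold is positive.} Otherwise~(S) holds for all $v$. As $v\to0$, the parameter $b$ decreases to a finite negative limit. So $s\to0$ and $x_+-x_-\to0$. But $g>0$ on $[z,x_+]$, while $g(x_-)\le0$ by Lemma~\ref{signs}. So $x_-$ lies to the left of the maximum of $g$. This maximum is at a point $z_0<z$ that does not depend on $b$. Hence $x_+-x_-\ge z-z_0$, a contradiction.

\smallskip
The proof of Theorem~\ref{main} is complete. \qed

\subsection{Back to examples}
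\begin{proof}[Proof of Corollary~\ref{cor}]
(1) Take all $w_k=0$, so that $\gamma=0$. Viewing steps as edges, a hypermap is then the dual of an arbitrary Eulerian orientation, and its faces are the vertices of this orientation.

(2) Take $w_2=1$ and no other weight, so that $\gamma=1$.

(3) Take $v=1$ and $w_2=\cdots=w_d=1$. The equation defining $z$ gives $\gamma=2-dz^{d-1}<2$.
\end{proof}

When $v=1$, the criterion $\gamma\le2$ is explicit. For instance, if $w_k$ is the only non-zero weight, the model is rough exactly when
\[
w_k\le\frac1k\Big(\frac{2k}{k-1}\Big)^{k-1}.
\]
For $k=2$, this is the threshold $\omega=2$ of the six-vertex model~\cite{ZJ,Kostov}. For $k=3$ the threshold is $3$.

Finally, let us check~\eqref{ampl} in the six-vertex model, where $v=1$ and $w_2=\omega\le2$. Here $f$ is affine, so $\cN=0$, $\ell=1/(2+\omega)$ and $2\cos\theta=-\omega$. Equation~\eqref{eqa} gives $a=\ell K_\kappa/K_\kappa(0)$. By Parseval's formula,
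\[
\rho=\frac{\ell^2}{4\pi K_\kappa(0)}=\frac{\sin\theta}{2(\pi-\theta)(2+\omega)^2},\qquad I=\frac{\ell^2}{K_\kappa(0)}=4\pi\rho .
\]
Since $h'=-1$, we get $q_n\sim4\pi\theta\,\mu^n/(n\log n)^2$. For $\omega=0$ and $\omega=1$, the angle $\theta$ is $\pi/2$ and $2\pi/3$. We recover both estimates in~\eqref{known}, including their constants.

\section{Final comments}\label{sec:final}

In the six-vertex model, equation~\eqref{diff} is linear, which explains its solution by theta functions. It is non-linear as soon as $v\ne1$, or as soon as vertices of degree $6$ or more are allowed. Theorem~\ref{main} shows that the non-linear terms change the growth rate and the angle $\theta$. They change the form of the asymptotic behaviour only by pushing this angle past $\pi$.

We end with three questions that our results do not answer.
\begin{itemize}
\item Our weights do not allow non-alternating vertices of degree $6$ or more. Such vertices can couple more than two consecutive levels of the height function, and Lemma~\ref{root} no longer closes. Do the Eulerian orientations of $6$-regular maps also number $c\,\mu^n/(n\log n)^2$?
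\item Chains of Hermitian matrices with a polynomial potential~\cite{GK,Parisi} lead to~\eqref{diff} with $f$ a polynomial. They describe the solid-on-solid model on maps with prescribed degrees. Can the estimates of Section~\ref{sec:drop} be adapted to them?
\item We have used the words \emph{rough} and \emph{smooth} only as names for two counting regimes. Can the angle $\theta$ be read off the fluctuations of the height function, for all the weights considered here?
\end{itemize}

\end{document}
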